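\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\calC}{\mathcal{C}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\MCG}{\mathcal{MCG}}
\newcommand{\bdy}{\partial}
\newcommand{\df}[1]{\langle #1 \rangle}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem*{introA}{Theorem~\ref{Thm:Main}}
\newtheorem*{introB}{Corollary~\ref{Cor:Split}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\begin{document}

\title{On the growth series of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the mapping class group of every orientable surface of
finite type has a finite symmetric generating set whose growth series
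is rational and whose geodesic words form a regular language.

The proof rests on an integer-valued length function that has only
finitely many cone types and is additive, up to a constant, along train
track splitting sequences.
\end{abstract}

\maketitle

\section{Introduction}

Train track splitting sequences are quasi-geodesics in the mapping class
group, and they do not backtrack in the curve complex of any subsurface.
Masur, Mosher, and Schleimer~\cite{MMS} prove both statements; the first
generalizes a theorem of Hamenst\"adt. Like the distance formula
of~\cite{MM00}, these results determine word length only up to a
multiplicative error. The \emph{growth series} $\sum_g t^{|g|_A}$ of a
generating set $A$ depends on exact lengths. Farb~\cite{Farb} asks
whether the mapping class group has a generating set for which this
series is a rational function. We show that it does.

\begin{introA}
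Suppose that $S$ is a connected orientable surface of finite type. Then
$\MCG(S)$ has a finite symmetric generating set $A$ so that there are
finitely many cone types, the geodesic words form a regular language,
and the growth series is rational.
\end{introA}

For this generating set the reverse triangle inequality along splitting
sequences has only an additive error.

\begin{introB}
For any surface $S$ with $\xi(S) \geq 2$ there is a constant $C$ with
the following property: Geodesics for $A$ project to
$C$--unparameterized quasi-geodesics in the curve complex of every
subsurface. If $x, p, y \in \MCG(S)$ occur in this order along a
splitting sequence then $d_A(x,p) + d_A(p,y) \leq d_A(x,y) + C$.
\end{introB}

Cone types are due to Cannon~\cite{Cannon}, whose argument gives rational
growth for every generating set of a hyperbolic group. Neumann and
Shapiro~\cite{NS}, and Antol\'in and Ciobanu~\cite{AC}, find good
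generating sets for many relatively hyperbolic groups.
Charney~\cite{Charney} treats braid groups with the Garside generators.
Mapping class groups are automatic by Mosher~\cite{Mosher}, and
Hamenst\"adt~\cite{HamBi} gives a biautomatic structure; these normal
forms are only known to be quasi-geodesic. In general rationality depends
on the generating set~\cite{Stoll}, and for some generating sets of
$\MCG(S)$ geodesics do backtrack in the curve complex~\cite{RV}. Our set
$A$ is large and is not explicit. We make no claim about the standard
generators. Nor do we show that our normal forms fellow-travel, so the
question of geodesic automaticity (see~\cite{DY}) remains open.

The proof has three tools: \emph{chains}, \emph{gates}, and
\emph{spokes}. Counting chains gives a length function $\sigma$ that is
additive, up to a constant, along hierarchy paths. The structure theorem
(\ref{Thm:Structure}) says that the error takes only finitely many forms.
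Gates then give a graph, with a free cocompact action, whose distance
function has the same finiteness property. Spokes identify the vertex
orbits of this graph with one another and so produce a Cayley graph.

Several ideas are borrowed. The colouring of subsurfaces and the use of
thick segments in curve complexes come from Bestvina, Bromberg, and
Fujiwara~\cite{BBF, BBF2}. Metrics defined by longest chains appear
in~\cite{HHP, PSZ}. Proposition~\ref{Prop:Product} is modelled on the
proof that products of recognizable trace languages are
recognizable~\cite{Traces}. Section~\ref{Sec:Graph} uses the higher block
construction of symbolic dynamics.

\section{Background}
\label{Sec:Back}

\subsection{Coarse geometry}

We write $O(1)$ for a quantity bounded in terms of $S$ and the choices
made in this section. A quantity is \emph{bounded} if it has a bound
depending only on the constants chosen so far. The following
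local-to-global principle is standard.

\begin{lemma}
\label{Lem:Broken}
Suppose that $A_0, \ldots, A_{k+1}$ are uniformly quasi-convex subsets of
a hyperbolic space. Suppose that, for $1 \leq j \leq k$, the
nearest-point projections of $A_{j-1}$ and $A_{j+1}$ to $A_j$ are
sufficiently far apart. Then for $i < j < l$ the projections of $A_i$ and
$A_l$ to $A_j$ lie near those of $A_{j-1}$ and $A_{j+1}$, respectively. A
geodesic from $A_0$ to $A_{k+1}$ crosses the gaps between these
projections in order. All constants depend only on those of hyperbolicity
and quasi-convexity. \qed
\end{lemma}

\subsection{Cone types}

The \emph{cone type} of $g$ is $\{h : |gh|_A = |g|_A + |h|_A\}$. By the
Myhill--Nerode theorem a language is regular if and only if only finitely
many sets of the form $\{v : uv \mbox{ is in the language}\}$ occur. The
generating function of a regular language is rational. See~\cite{ECH}.

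\subsection{Surfaces and subsurface projection}

Until Theorem~\ref{Thm:Main} we assume that $\xi(S) = 3g - 3 + n \geq 2$.
Let $G$ be the quotient of $\MCG(S)$ by the kernel of its action on
curves. This kernel has order at most two, and $G$ has no non-trivial
finite normal subgroup. Fix a word metric on $G$, a finite area
hyperbolic metric on $S$, and a finite filling set of curves $\mu$.

A \emph{domain} is an essential connected subsurface other than a pair of
pants. Annuli and $S$ itself are allowed; we identify an annulus with its
core. We use the projections $\pi_Y$ and the distances $d_Y$
of~\cite{MM00}. For $x \in G$ we set $\pi_Y(x) = \pi_Y(x\mu)$. We need
the following facts~\cite{MM99, MM00, Behrstock}.
\begin{itemize}
\item The curve complexes $\calC(Y)$ are hyperbolic.
\item (Bounded geodesic image) If $W \subsetneq Y$ then a geodesic in
$\calC(Y)$ that stays three away from $\bdy W$ has projection of diameter
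$O(1)$ in $\calC(W)$.
\item (Behrstock's inequality) If $Y$ and $W$ overlap and $a$ cuts both
then $\min \{ d_Y(a, \bdy W), d_W(a, \bdy Y) \} = O(1)$.
\item For any $D$ only finitely many curves or group elements $a$ have
$d_Y(a, 1) \leq D$ for all domains $Y$ that they cut.
\end{itemize}

\begin{definition}
Suppose that $a$ and $b$ are curves or elements of $G$. Then $p \in G$ is
\emph{$D$--between} $a$ and $b$ if, for every domain $Y$ cut by both,
$\pi_Y(p)$ is within $D$ of a geodesic from $\pi_Y(a)$ to $\pi_Y(b)$. We
omit $D$ when it is bounded.
\end{definition}

There is a constant $D_0$ with two properties. Any two elements of $G$
are joined by a \emph{hierarchy path}: an edge path on which every point
is $D_0$--between every earlier and every later point~\cite{MM00}. Any
three elements have a \emph{median}: a point $D_0$--between each
pair~\cite{BM}.

\subsection{Colours}

By~\cite{BBF} the domains fall into finitely many \emph{colours},
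permuted by $G$, so that distinct domains of one colour overlap. Annuli
and non-annuli receive different colours. For each colour $i$ there is a
hyperbolic space $\calC_i$ containing every $\calC(Y)$ of that colour as a
totally geodesic subspace. Nearest-point projection to $\calC(Y)$ agrees,
up to $O(1)$, with subsurface projection. There are maps $\Phi_i \colon G
\to \calC_i$, compatible with these projections, whose product is a
quasi-isometric embedding. Each $\Phi_i$ sends medians to within $O(1)$
of centres of triangles~\cite{HP}. So $p$ is between $x$ and $y$ if and
only if every $\Phi_i(p)$ is near a geodesic $[\Phi_i x, \Phi_i y]$.

\subsection{Laminations}

Realize curves as geodesics. Let $\calL$ be the closure of the set of
curves in the space of geodesic laminations, with the Hausdorff metric
$d_H$. It is compact and curves are isolated in it. Laminations having
asymptotic leaves share a minimal sublamination.

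Suppose that curves $c_n$ converge to $\lambda$ and that $\nu \subset
\lambda$ is minimal. If $\nu$ is a curve and $\lambda \neq \nu$ then $c_n$
crosses $\nu$ and $d_\nu(c_n, 1) \to \infty$; the sign of the twisting is
determined by $\lambda$. If $\nu$ fills a non-annular domain $Y$ then
$\pi_Y(c_n)$ converges to the point $\nu$ of $\bdy \calC(Y)$
\cite{Klarreich, HamBdy}.

\section{Transporting curves}

Think of $p^{-1} c$ as the curve $c$ seen from $p$. We show that a picture
of $c$ at finite resolution remains useful however far we move, provided
that we move away from $c$.

\begin{lemma}
\label{Lem:Untwist}
Suppose that curves $c_n$ and $c'_n$ converge to a lamination $\lambda$
that is not a curve. Suppose that $1$ is $D$--between $c_n$ and $z_n$,
where the $z_n$ are curves or elements of $G$. After passing to a
subsequence there are multitwists $T_n$ with the following properties:
\begin{itemize}
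\item $T_n$ twists only about closed leaves $\gamma$ of $\lambda$ with
$d_\gamma(1, z_n) \to \infty$.
\item $T_n c_n$ and $T_n c'_n$ converge to $\lambda$.
\item Let $b_n$ be curves, none a leaf of $\lambda$, that equal $T_n z_n$
or have bounded intersection with $T_n z_n \mu$. Then no limit of the
$b_n$ shares a minimal sublamination with $\lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
Pass to a subsequence so that each closed leaf $\gamma$ is missed by every
$z_n$, or has $d_\gamma(1, z_n)$ bounded, or has $d_\gamma(1, z_n) \to
\infty$. In the last case choose the power of the twist about $\gamma$ to
make $d_\gamma(1, T_n z_n)$ bounded. Since $1$ is between $c_n$ and $z_n$,
these twist about $\gamma$ in opposite directions. So $T_n$ adds to the
twisting of $c_n$ and of $c'_n$. It inserts copies of $\gamma$ at
crossings whose angles tend to zero, and so the limit is unchanged.

Suppose that a limit of the $b_n$ contains a minimal $\nu \subset
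\lambda$. If $\nu$ is a curve then $d_\nu(1, b_n) \to \infty$, contrary to
the choice of $T_n$. Otherwise $\nu$ fills a non-annular domain $Y$. As
$T_n$ does not change projections to $Y$, both $\pi_Y(c_n)$ and
$\pi_Y(z_n)$ converge to $\nu \in \bdy \calC(Y)$. So $1$ is not
$D$--between them, a contradiction.
\end{proof}

\begin{proposition}
\label{Prop:Transport}
For every $D$ and $\eta > 0$ there is $\epsilon > 0$ with the following
property: Suppose that $p$ is $D$--between a curve $c$ and $g \in G$. If
$c'$ is a curve with $d_H(p^{-1}c, p^{-1}c') < \epsilon$ then
$d_H(g^{-1}c, g^{-1}c') < \eta$.
\end{proposition}

\begin{proof}
Take $p = 1$ and suppose that $c_n, c'_n, g_n$ are counterexamples with
$\epsilon \to 0$. We may assume that $c_n$ and $c'_n$ converge to
$\lambda$, which is not a curve as curves are isolated. Apply
Lemma~\ref{Lem:Untwist} and replace all three sequences by their images
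under $T_n$. This does not change $g_n^{-1} c_n$ or $g_n^{-1} c'_n$. We
may assume that these converge, to $\lambda_1$ and $\lambda_2$. It
suffices to prove that $\lambda_1 \subset \lambda_2$, since the rest of
the argument is symmetric in $c_n$ and $c'_n$.

Among $\xi(S) + 1$ filling systems with no curve in common there is one,
$\omega$, so that along a subsequence $\omega_n = g_n \omega$ contains no
leaf of $\lambda$. By Lemma~\ref{Lem:Untwist} no limit of lifts of
$\omega_n$ is equal or asymptotic to a leaf of $\lambda$. This has two
consequences. The angles between $c_n$ and $\omega_n$ are bounded below.
Also, there is $R$ so that every segment of $c_n$ of length $R$ crosses
$\omega_n$. For the regions of $S - \omega_n$ are disks and
once-punctured disks with boundedly many sides, and a long segment of a
simple closed geodesic in such a region follows one side closely for a
long time.

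Fix a point on a lifted leaf $\ell$ of $\lambda_1$. Choose lifts $\ell_1,
\ell_2$ of curves of $\omega$, crossing $\ell$, so that every geodesic
crossing both passes as near to this point as we like. Take lifts of
$g_n^{-1} c_n$ converging to $\ell$. Only boundedly many lifts of $\omega$
cross such a lift and also meet or separate $\ell_1$ and $\ell_2$. This
count is topological. So a lift of $c_n$ crosses $g_n \ell_1$ and $g_n
\ell_2$ with boundedly many crossings of $\omega_n$ in between. These two
crossings are therefore a bounded distance apart, and their angles are
bounded below. Thus for large $n$ a lift of $c'_n$ also crosses $g_n
\ell_1$ and $g_n \ell_2$. It follows that the chosen point lies in
$\lambda_2$.
\end{proof}

\subsection{Twisting numbers}

Fix a curve $\gamma$ and a lift $\tilde\gamma$; let $\gamma$ also denote a
generator of its stabilizer. The lifts of $\gamma$ adjacent to
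$\tilde\gamma$ on a given side are linearly ordered. Suppose that a lift
$\tilde a$ of a curve $a$ crosses $\tilde\gamma$. Let $\tilde a^-$ and
$\tilde a^+$ be the adjacent lifts that it crosses on the left and on the
right. Two such lifts \emph{link} if $\tilde a^-, \tilde b^-$ occur in one
strict order and $\tilde a^+, \tilde b^+$ in the other. For curves $a, b$
crossing $\gamma$ define
\[
e_\gamma(a,b) = \max_{\tilde a, \tilde b} \,
\# \{ j : \tilde a \mbox{ links } \gamma^j \tilde b \}.
\]
This is symmetric, $G$--invariant, and equal to $d_\gamma(a,b) + O(1)$. A
Dehn twist about $\gamma$ replaces $(\tilde a^-, \tilde a^+)$ by $(\tilde
a^-, \gamma^{\pm 1} \tilde a^+)$. So, once $e_\gamma(a,b)$ exceeds $O(1)$,
\begin{equation}
\label{Eqn:Twist}
\mbox{twisting $a$ once away from $b$ adds exactly one to $e_\gamma(a,b)$.}
\end{equation}

\begin{lemma}
\label{Lem:Twist}
There is $L_0 = O(1)$ so that for every curve $\gamma$ and every $D$ there
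is $\eta > 0$ with the following property: Suppose that $1$ is
$D$--between curves $a$ and $b$, that $d_\gamma(a,b) \geq L_0$, and that
$d_\gamma(a,1) \leq D$. If $a'$ is a curve with $d_H(a,a') < \eta$ then
$a'$ crosses $\gamma$ and $e_\gamma(a',b) = e_\gamma(a,b)$.
\end{lemma}

\begin{proof}
Take counterexamples $a_n, a'_n, b_n$ with $a_n, a'_n \to \lambda$. Since
$d_\gamma(a_n, 1) \leq D$ the lamination $\lambda$ crosses $\gamma$, and so
does $a'_n$. Apply Lemma~\ref{Lem:Untwist} with $z_n = b_n$. A curve
$\gamma'$ twisted by $T_n$ is far from $1$, in $\calC(\gamma')$, for both
$a_n$ and $b_n$. If $\gamma'$ crossed $\gamma$ then Behrstock's inequality
would give $d_\gamma(a_n, b_n) = O(1)$. So $T_n$ fixes $\gamma$, and we may
assume that $T_n = 1$. Behrstock's inequality also bounds $d_{b_n}(a_n,
\gamma)$, so $b_n$ is not eventually a leaf of $\lambda$. Thus no limit of
the $b_n$ has a leaf asymptotic to a leaf of $\lambda$.

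Up to the action of $\gamma$, each lift of $a_n$ crossing $\tilde\gamma$ is
close to a lift of $a'_n$, and conversely. So there are lifts $\tilde a_n$
and $\tilde a'_n$, converging to a leaf $\ell$ that crosses
$\tilde\gamma$, and lifts $\tilde b_n$ linking exactly one of them. Then on
one side, say the right, $\tilde a_n^+$ and $\tilde a_n'^+$ are distinct
and $\tilde b_n^+$ lies weakly between them. If $\ell$ crossed another lift
of $\gamma$ on the right then $\tilde a_n^+$ and $\tilde a_n'^+$ would
eventually agree. So it does not, and all three lifts converge to the
right endpoint of $\ell$. Hence $\tilde b_n$ subconverges to a geodesic
asymptotic to $\ell$, a contradiction.
\end{proof}

\subsection{Positions along a geodesic}

\begin{lemma}
\label{Lem:Position}
Suppose that $Y$ is a non-annular domain and $P = (\alpha_j)$ is a finite
geodesic in $\calC(Y)$. There is an integer-valued function $\hat\rho$ on
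the curves cutting $Y$ so that:
\begin{itemize}
\item $\hat\rho(c)$ depends only on the isotopy class of $c \cap Y$.
\item $\hat\rho(c)$ is within $O(1)$ of the index of a vertex of $P$ nearest
to $\pi_Y(c)$.
\item There is $\eta > 0$ so that, if $c$ cuts $Y$ and $d_H(c,c') < \eta$,
then $c'$ cuts $Y$ and $\hat\rho(c') = \hat\rho(c)$.
\end{itemize}
\end{lemma}

\begin{proof}
Give the interior of $Y$ a complete metric of finite area. Restriction to
$Y$ is induced by a monotone quotient of the circle at infinity. So it
maps $\calL$ continuously onto a compact space $\calL_Y$ of laminations,
whose leaves may run into the cusps; the empty lamination is isolated in
it. The space $\calL_Y$ is totally disconnected (compare~\cite{ZB}).
Indeed, no leaf is asymptotic to the axis of a non-simple closed geodesic.
So having a leaf that crosses two given disjoint such axes is an open and
closed condition, and these conditions separate points.

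It now suffices to show that the nearest vertex varies by $O(1)$ near any
non-empty $\lambda \in \calL_Y$. If $\lambda$ is a finite union of arcs
then nearby curves contain one of these arcs. If $\lambda$ contains a
minimal $\nu$ filling $Y$ then nearby curves project close to $\nu \in \bdy
\calC(Y)$. Otherwise $\lambda$ contains a minimal $\nu$ filling a proper
subdomain $W$. Then a nearby curve equals $\nu$ or has very large
projection to $W$. By the bounded geodesic image theorem, geodesics from it
to the ends of $P$ pass near $\bdy W$. So its nearest vertex is within
$O(1)$ of that of $\bdy W$.
\end{proof}

\section{Counting chains}

Fix $L$, much larger than all constants written $O(1)$. Consider pairs of
curves in a non-annular domain $Y$ whose distances in $Y$ and in all of its
subdomains are at most $200L$. There are finitely many such pairs up to
homeomorphism. Choose $K$ so that every such pair is joined by a geodesic
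in $\calC(Y)$ whose vertices pairwise intersect at most $K$ times.

\begin{definition}
A \emph{segment} is a geodesic $\alpha_{-4L}, \ldots, \alpha_{4L}$ in
$\calC(Y)$, for non-annular $Y$, whose vertices pairwise intersect at most
$K$ times. An \emph{object} is a segment or an annulus; it has the colour of
its domain. The \emph{marker} of a segment is $\bdy Y \cup \alpha_0$. The
marker of an annulus is its core.
\end{definition}

There are finitely many $G$--orbits of objects. The stabilizer of a segment
$P$ acts on $Y$ through a finite group. So Lemma~\ref{Lem:Position} gives,
equivariantly, a finite set of functions $\hat\rho$ for each $P$, closed
under change of sign. Define the \emph{depth}
\[
e_P(a,b) = \max_{\hat\rho} \, \min \{ -\hat\rho(a), \hat\rho(b) \}.
\]
For an annulus $\gamma$ the depth is $e_\gamma(a,b)$. The depth is
$-\infty$ if $a$ or $b$ misses the domain. For finite sets of curves we take
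the maximum over their elements.

\begin{definition}
A \emph{chain} from $x$ to $y$ is a sequence $P_1, \ldots, P_k$ of objects
of one colour so that
\[
e_j = e_{P_j}(m_{j-1}, m_{j+1}) \geq L \qquad (1 \leq j \leq k).
\]
Here $m_j$ is the marker of $P_j$, while $m_0 = x\mu$ and $m_{k+1} = y\mu$.
The \emph{score} of $P_j$ is $\max \{ e_j - 2L, 0 \}$. Let $\sigma_i(x,y)$
be the largest total score of a chain of colour $i$; the empty chain is
allowed. Set $\sigma = \sum_i \sigma_i$.
\end{definition}

The \emph{span} of $P_j$ is the part of the segment, or of the quasi-line
$\calC(\gamma)$, between the projections of $m_{j-1}$ and $m_{j+1}$. Apply
Lemma~\ref{Lem:Broken} in $\calC_i$ to the quasi-lines, or to the central
subsegments of radius $L/4$. We find that $[\Phi_i x, \Phi_i y]$ follows all
of the spans, in order, and that no point is within $O(1)$ of more than three
of them. If $P_j$ is an annulus then $m_{j-1}$ and $m_{j+1}$ project within
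$O(1)$ of $x$ and $y$. In particular $\sigma_i$ is finite and grows at most
linearly. It is also symmetric, and $\sigma$ is $G$--invariant.

\begin{lemma}
\label{Lem:Additive}
There is a constant $C$ so that $\sigma_i(x,y) \leq \sigma_i(x,z) +
\sigma_i(z,y) + C$ for all $x, y, z$. If $z$ is $D_0$--between $x$ and $y$
then also $\sigma_i(x,y) \geq \sigma_i(x,z) + \sigma_i(z,y) - C$.
\end{lemma}

\begin{proof}
The gap between the thresholds $L$ and $2L$ allows us to \emph{trim} a
chain. Delete the objects of score zero from one end. The new last object
has depth more than $2L$. So we may replace the marker following it by any
set of curves that projects at least as far along it, up to $O(1)$. The
result is still a chain, and the score drops by at most $O(1)$.

Take a chain from $x$ to $y$, and let $w$ be the centre of the triangle
$\Phi_i x, \Phi_i y, \Phi_i z$. Delete the objects whose spans come near $w$.
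After trimming, the earlier objects form a chain from $x$ to $z$ and the
later ones form a chain from $z$ to $y$. If a deleted annulus has span of
length at least $3L$ on one side of $w$ then retain it on that side. The
total loss is bounded, proving the first inequality.

For the second, take chains from $x$ to $z$ and from $z$ to $y$ and trim both
at $z$. Their spans lie along $[\Phi_i x, \Phi_i y]$, on opposite sides of
$\Phi_i z$. If the two objects nearest $z$ are the same annulus then merge
them. Otherwise the marker of each projects to the other at least as far as
$z$ does, up to $O(1)$. In either case the concatenation is a chain, and the
loss is bounded.
\end{proof}

\begin{lemma}
\label{Lem:Proper}
$\sigma(x,y)$ tends to infinity with the word distance from $x$ to $y$.
\end{lemma}

\begin{proof}
A long hierarchy path from $x$ to $y$ divides into many subpaths, each moving
at least $100L$ in some domain. Fix one of them. Let $Y$ have least complexity
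among the domains in which some part of it moves $100L$. If $Y$ is an annulus
then it has depth at least $3L$ for the ends of the subpath. If not, take a
part that moves about $20L$ in $Y$. By the choice of $K$ it follows a segment,
which again has depth at least $3L$.

Many of these objects have the same colour $i$, and they occur in order along
$[\Phi_i x, \Phi_i y]$. Either one annulus occurs many times, and so has large
depth, or many distinct objects occur. In the latter case they form a chain in
which every score is positive.
\end{proof}

Write $|g| = \sigma(1,g)$ and define the \emph{defect}
\[
\df{x,p,y} = \sigma(x,p) + \sigma(p,y) - \sigma(x,y), \qquad
\df{g,h} = \df{1, g, gh}.
\]
If $m$ is a median of $x, p, y$ then Lemma~\ref{Lem:Additive} shows that
$\df{x,p,y} - 2\sigma(p,m)$ is bounded. Using Lemma~\ref{Lem:Proper}, and
summing along hierarchy paths, we deduce:

\begin{proposition}
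\label{Prop:Sigma}
The function $\sigma$ is quasi-isometric to the word metric. Defects are
bounded below. The defect $\df{x,p,y}$ is bounded above if and only if $p$ is
between $x$ and $y$, each bound depending only on the other. \qed
\end{proposition}

We will also use the identity
\begin{equation}
\label{Eqn:Cocycle}
\df{g,h} + \df{gh,k} = \df{h,k} + \df{g,hk}.
\end{equation}

\section{The structure theorem}

\subsection{Stations}

Each object $P$ has a coordinate $\rho$, well-defined up to $O(1)$. For a
segment this is the index of the nearest vertex. For an annulus it is the
amount of twisting. Suppose that $h$ is $O(1)$--between $y$ and $x$. We call
$h$ a \emph{station} for $P$ if
\[
\rho(y) + L/10 \leq \rho(h) \leq \rho(x) - L/10.
\]

\begin{lemma}
\label{Lem:Station}
If $h$ is a station for $P$ then $h^{-1}P$ lies in a fixed finite set of
objects.
\end{lemma}

\begin{proof}
Let $Y$ be the domain of $P$. We bound the distance from $h$ to the curves of
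$P$ in every domain $W$ that they cut.

Suppose that $W$ overlaps or properly contains $Y$, and that $\pi_W(h)$ is far
from $\bdy Y$. Then the geodesic in $\calC(W)$ from $h$ to one of $y$ and $x$
stays far from $\bdy Y$. By Behrstock's inequality or by bounded geodesic image,
this endpoint is within $O(1)$ of $h$ in $\calC(Y)$, a contradiction.

This finishes the proof for an annulus. For a segment, $\pi_Y(h)$ is within
$O(1)$ of $P$, and it remains to consider $W \subsetneq Y$. The vertices of $P$
that cut $W$ are boundedly close in $\calC(W)$. If $\bdy W$ is at least $L/20$
from $\pi_Y(h)$ then $\pi_W(h)$ is close to them, by bounded geodesic image. If
not, the same theorem shows that $\pi_W(y)$ and $\pi_W(x)$ are close to them.
Thus so is $\pi_W(h)$.
\end{proof}

\subsection{Finitely many defects}

\begin{theorem}
\label{Thm:Structure}
For every $D$ there is a finite partition of $G$ with the following property: If
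$g$ and $\bar g$ lie in the same class and $\df{g,h} \leq D$ then $\df{\bar g, h}
= \df{g,h}$.
\end{theorem}

\begin{proof}
We first attach to each $y \in G$ a \emph{profile}, drawn from a finite set.
Partition $\calL$ into finitely many cells of very small diameter $\epsilon$. The
\emph{view} from $h$ of a finite set of curves $m$ is the set of cells meeting
$h^{-1} m$.

Suppose that $1$ is $D_0$--between $y$ and $x$. Fix a colour $i$ and a chain $P_1,
\ldots, P_k$ from $y$ to $x$ of largest score. Orient each coordinate so that
$\rho(y) < \rho(x)$. Let $j$ be the largest index for which $P_j$ satisfies
$\rho(1) \geq \rho(x) - L/4$; take $j = 0$ if there is none.

A hierarchy path from $y$ to $1$ contains a station $h^-$ for $P_j$ with
$\rho(h^-) \geq \rho(x) - L/2$. If $1$ is a station for $P_{j+1}$ then put $h^+ =
1$. If not, a hierarchy path from $1$ to $x$ contains a station $h^+$ with
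$\rho(h^+) \leq \rho(y) + L/5$. When $j = 0$ take $h^- = y$, and when $j = k$ take
$h^+ = x$. By Lemma~\ref{Lem:Station}, $1$ is between each curve of $m_j$ and
$h^+$. It is also between each curve of $m_{j+1}$ and $h^-$.

There is one \emph{exceptional} case: $P_{j+1}$ is an annulus $\gamma$ and
$\rho(1) > \rho(y) + 4L$. Then $\gamma$ lies in a finite set. Let $T$ be the twist
about $\gamma$ that moves toward $y$, and choose $n > 0$ so that $\rho(T^n) =
\rho(y) + 3L + O(1)$. Redefine $h^+ = T^n$. This changes the projections of $h^+$ to
all other domains by a bounded amount. Outside the exceptional case put $T = 1$ and
$n = 0$.

Let $s$ be $n$ plus the sum of the scores of $P_1, \ldots, P_j$. Splitting the chain
as in Lemma~\ref{Lem:Additive} shows that $s - \sigma_i(y,1)$ and $\sigma_i(y,x) - s
- \sigma_i(1,x)$ are bounded above. By the same lemma their sum is bounded below, so
both are bounded. The \emph{record} of the chain consists of
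\begin{itemize}
\item the colour $i$, the element $T$, and the integer $s - \sigma_i(y,1)$,
\item the view of $m_j$ from $T^n$, and
\item the view of $m_{j+1}$ from $1$.
\end{itemize}
There are finitely many possible records. The profile of $y$ is the set of all
records, as $x$, $i$, and the chain vary.

\medskip\noindent
\emph{Claim.} If $y$ and $\bar y$ have the same profile and $1$ is $D_0$--between $y$
and $x$ then
\[
\sigma(\bar y, x) - \sigma(\bar y, 1) \geq \sigma(y,x) - \sigma(y,1).
\]

To prove this, fix $i$ and a best chain from $y$ to $x$. Some best chain $\bar P_1,
\bar P_2, \ldots$ from $\bar y$ to some $\bar x$ has the same record. Mark its data
with bars and consider
\[
\bar P_1, \ldots, \bar P_{\bar\jmath}, \; P_{j+1}, \ldots, P_k.
\]
Only the depths of $\bar P_{\bar\jmath}$ and $P_{j+1}$ can change.

Consider $P_{j+1}$, outside the exceptional case. For each curve $a \in m_j$ there is
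$\bar a \in \bar m_{\bar\jmath}$ with $d_H(a, \bar a) < \epsilon$. By
Proposition~\ref{Prop:Transport} these are as close as we like when seen from $h^+$.
Seen from there $P_{j+1}$ is one of finitely many objects, so one $\epsilon$ serves for
all. If $P_{j+1}$ is a segment then Lemma~\ref{Lem:Position} shows that its depth does
not drop. If it is an annulus $\gamma$ then we use Lemma~\ref{Lem:Twist}, based at
$h^+$. Its hypotheses hold. Indeed $d_\gamma(m_j, h^+) \leq 4L + O(1)$. Also, $h^+$
projects to $P_{j+2}$ near $\gamma$, so $P_{j+2}$ has a station between $h^+$ and $x$;
thus $h^+$ is between the curves of $m_j$ and those of $m_{j+2}$. (If $j + 1 = k$ use $x$
in place of this station.)

In the exceptional case $T^{n - \bar n} \bar m_{\bar\jmath}$ and $m_j$ have the same view
from $h^+ = T^n$. So Lemma~\ref{Lem:Twist} applies to them. By~\eqref{Eqn:Twist} the depth
of $P_{j+1}$ then rises by at least $\bar n - n$. All depths involved exceed $2L$, so the
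score does the same.

For $\bar P_{\bar\jmath}$ we replace $\bar m_{\bar\jmath + 1}$ by $m_{j+1}$. These have the
same view from $1$. Apply the argument of the non-exceptional case to the barred chain,
read backwards, at the station $\bar h^-$. Again the depth does not drop.

So we have a chain from $\bar y$ to $x$ of score at least $\sigma_i(y,x) - s + \bar s$.
Since $s - \sigma_i(y,1) = \bar s - \sigma_i(\bar y, 1)$, summing over $i$ proves the claim.

\medskip
If $\df{y,1,x} \leq D$ then some point $p$, at distance at most $R = R(D)$ from $1$, is
$D_0$--between $y$ and $x$. Classify $y$ by the profiles of $p^{-1} y$ and the integers
$\sigma(y,p) - \sigma(y,1)$, for all $p$ in the ball of radius $R$. If $\bar y$ is in the
same class then the claim, applied at $p$, gives $\df{\bar y, 1, x} \leq \df{y,1,x}$.
Exchanging $y$ and $\bar y$ gives equality. Now put $g = y^{-1}$ and $h = x$.
\end{proof}

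\section{Recognizable functions}

\begin{definition}
A function $c$ from $G$ to a finite set is \emph{recognizable} if for every $D$ there is a
finite partition of $G$ with the following property: If $g$ and $\bar g$ lie in the same
class and $\df{g,h} \leq D$ then $c(gh) = c(\bar g h)$.
\end{definition}

We always assume that such partitions refine those of Theorem~\ref{Thm:Structure}. The
following functions are recognizable:
\begin{itemize}
\item Any function of finitely many recognizable functions.
\item Any function that is constant off a finite set.
\item The function $k \mapsto \min \{ \df{g_0, k}, D \}$, for fixed $g_0$ and $D$.
By~\eqref{Eqn:Cocycle} it suffices to record the classes of $g$ and $g_0 g$ and a
truncation of $\df{g_0, g}$.
\item The function $k \mapsto c(k^{-1})$, if $c$ is recognizable. For a matrix with finitely
many distinct rows and entries has finitely many distinct columns.
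\end{itemize}

We now show that one may also quantify over a point between $1$ and $k$. Two such points need
not occur in any order; the next lemma describes how they differ.

\begin{lemma}
\label{Lem:Rectangle}
For every $D$ there are a finite set $B \subset G$ and a finite list of pairs $(U, U')$ of
disjoint subsurfaces with the following property: Suppose that $u$ and $g$ are $D$--between
$1$ and $k$. Then
\[
u = rsb, \qquad g = rtb', \qquad k = rste,
\]
where $b, b' \in B$, and $s$ and $t$ are supported in the members $U$ and $U'$ of a pair on the
list. Furthermore $r$ is between $1$ and each of $u, g$, while $rst$ is between each of $u, g$
and $k$.
\end{lemma}

\begin{proof}
Let $r$ be a median of $1, u, g$. In each domain the projections of $u$ and $g$ lie along the
geodesic from $1$ to $k$, and $r$ is near the earlier one. Fix a threshold that is large
compared with $D$. Let $\mathcal{U}$ be the set of domains in which $u$ is ahead of $g$ by more
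than the threshold. Let $\mathcal{U}'$ be the set in which $g$ is so far ahead of $u$.

Any $W \in \mathcal{U}$ and $W' \in \mathcal{U}'$ are disjoint. If they overlapped then, by
Behrstock's inequality, every point between $1$ and $k$ would finish a certain one of them before
starting the other. One of $u$ and $g$ violates this. Suppose that $W \subset W'$. As $u$ has
started $W$, bounded geodesic image shows that $u$ has reached $\bdy W$ in $\calC(W')$. So $g$ is
well past $\bdy W$ and has finished $W$, a contradiction. The case $W' \subset W$ is symmetric.

Let $V$ and $V'$ be the disjoint subsurfaces filled by $\mathcal{U}$ and $\mathcal{U}'$; they may be
empty or disconnected. Suppose that $\bdy V$ cuts a domain $Z$. Then $Z \notin \mathcal{U}$, so
$d_Z(r,u)$ is bounded. Also $Z$ overlaps or contains some $W \in \mathcal{U}$. Since $d_W(r,u)$ is
large, $\bdy W$ is boundedly close to $r$ and $u$ in $\calC(Z)$, and so is $\bdy V$. Thus $\bdy V$
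has bounded intersection with $r\mu$ and with $u\mu$. As $r$ and $u$ have boundedly close
projections outside of $V$, there is $\phi$ supported in $V$ with $\phi r$ boundedly close to $u$.
Likewise there is $\phi'$ supported in $V'$ with $\phi' r$ boundedly close to $g$.

Put $s = r^{-1} \phi r$, $t = r^{-1} \phi' r$, and $(U, U') = (r^{-1} V, r^{-1} V')$. In every domain
$rst = \phi \phi' r$ projects near the later of $u$ and $g$. This gives the last statement.
\end{proof}

\begin{proposition}
\label{Prop:Product}
Suppose that $c_1$ and $c_2$ are recognizable and fix $D_1$. Then the function
\[
c(k) = \big\{ \big( c_1(u), c_2(v), \df{u,v} \big) : uv = k, \; \df{u,v} \leq D_1 \big\}
\]
is recognizable.
\end{proposition}

\begin{proof}
Fix $D$. Suppose that $k = gh = uv$ with $\df{g,h} \leq D$ and $\df{u,v} \leq D_1$. Apply
Lemma~\ref{Lem:Rectangle}. Since $s$ and $t$ commute,
\[
u = r \cdot sb, \qquad v = b^{-1}t \cdot e, \qquad h = b'^{-1} s e.
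\]
The numbers $\df{r, sb}$, $\df{b^{-1}t, e}$, and $\theta = |r| + |b^{-1}t| - |g|$ are bounded in
absolute value by some $D' \geq D$. Fix a finite partition that serves for $c_1$, $c_2$, and $D'$.

Classify any $g$ by its class in this partition together with the set of all tuples
\[
\big( U', \; b, \; b', \; \mbox{class of $r$}, \; \mbox{class of $b^{-1}t$}, \; \theta \big)
\]
arising from factorizations $g = rtb'$ with $t$ supported in $U'$ and $|\theta| \leq D'$. Suppose that
$\bar g$ is classified as $g$ is. Then $\bar g = \bar r \bar t b'$, with the same tuple as above. Put
$\bar u = \bar r s b$ and $\bar v = b^{-1} \bar t e$. As $s$ commutes with $\bar t$ we have $\bar u \bar v
= \bar g h$. Also $c_1(\bar u) = c_1(u)$ and $c_2(\bar v) = c_2(v)$. Finally,
\[
\df{u,v} = \theta + \big( |sb| + |e| - |h| \big) - \df{r,sb} - \df{b^{-1}t, e} + \df{g,h},
\]
and no term on the right changes when the bars are added. So $c(gh) \subset c(\bar g h)$, and equality
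follows by symmetry.
\end{proof}

\section{Building a graph}
\label{Sec:Graph}

\subsection{Gates}

Suppose that $x \in G$ and that $Z \subset G$ is non-empty. There is a \emph{meet} $m$ of $Z$: for every
$i$, the point $\Phi_i m$ is within $O(1)$ of the place where the geodesics $[\Phi_i x, \Phi_i z]$, $z \in
Z$, first diverge. To find it, fix $z_0 \in Z$. For each colour choose the $z_i \in Z$ that diverges from
$z_0$ earliest, and take iterated medians with $x$. The number of medians is the number of colours, so the
error does not depend on $Z$.

Similarly, suppose that the points of a finite set $Q$ are between $x$ and $z_0$. Then $Q$ has a
\emph{join}: a point whose image in each $\calC_i$ is boundedly close to the point of $\Phi_i Q$ furthest
from $\Phi_i x$.

Choose $D_1 \geq 0$ so that $\df{x,q,z} \leq D_1$ whenever $z \in Z$ and $q$ lies on a hierarchy path from
$x$ to a meet of $Z$. For a finite set $Q$ containing $x$ define
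\[
B(x,Q) = \{ y : \df{x,q,y} \leq D_1 \mbox{ for all } q \in Q \}.
\]
If this set is non-empty then $Q$ has a join $p$. There is a constant $D_2 \geq D_1$, independent of $x$
and $Q$, so that
\begin{equation}
\label{Eqn:Gate}
\df{q,p,y} \leq D_2 \qquad \mbox{for all $q \in Q$ and $y \in B(x,Q)$.}
\end{equation}

\begin{definition}
A \emph{gate} is a triple $(p, B, f)$ for which there are $x$ and $Q$ so that $B = B(x,Q)$ is non-empty,
$p$ satisfies~\eqref{Eqn:Gate}, and $f \colon B \to \mathbb{Z}$ is given by $f(y) = \sigma(x,y) -
\sigma(x,p)$. We call $p$ the \emph{location}.
\end{definition}

\begin{lemma}
\label{Lem:FiniteGates}
There are finitely many gates located at $1$. For each of them the function equal to $f(y) - |y|$ on $B$,
and to $\infty$ elsewhere, takes finitely many values and is recognizable.
\end{lemma}

\begin{proof}
We have $f(y) - |y| = -\df{x,1,y}$ and
\[
\df{x,q,y} = \df{x,q,1} + \df{x,1,y} - \df{q,1,y}.
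\]
By~\eqref{Eqn:Gate}, membership in $B$ and the value $f(y) - |y|$ depend only on the function $q \mapsto \min
\{ \df{q,1,y}, D_2 + 1 \}$. By Theorem~\ref{Thm:Structure} this function is determined by its values at
finitely many fixed points $q$. Each of these values is a recognizable function of $y$.
\end{proof}

In particular $B$ always contains a point boundedly close to $p$. For gates $v = (p,B,f)$ and $w =
(p',B',f')$ write $v \leq w$ if $B' \subset B$ and $f - f'$ is constant on $B'$. The constant is the
\emph{weight}. This relation is transitive, and weights add. Evaluating at a point of $B'$ near $p'$ shows
that the weight differs from $\sigma(p,p')$ by a bounded amount. It follows that
\begin{equation}
\label{Eqn:Beyond}
\df{p, p', y} \mbox{ is bounded, for all } y \in B'.
\end{equation}

\begin{lemma}
\label{Lem:Interpolate}
If $v \leq w$ then there are gates $v = v_0 \leq v_1 \leq \cdots \leq v_N = w$ with consecutive locations
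boundedly close.
\end{lemma}

\begin{proof}
Suppose that $v$ is defined by $x$ and $Q$, and pick $y_0 \in B'$ near $p'$. On $B'$ the function
$\sigma(x, \cdot) - \sigma(p', \cdot)$ has bounded oscillation. Evaluating at $y_0$ shows that $p'$ is between
$x$ and every point of $B'$. So the meet $m$ of $B'$ is boundedly close to $p'$.

Let $x = q_0, q_1, \ldots, q_l = m$ be a hierarchy path and put $Q_j = Q \cup \{ q_0, \ldots, q_j \}$. By the
choice of $D_1$ we have $B' \subset B(x, Q_j) \subset B$. Let $u_j$ be the gate defined by $x$ and $Q_j$ and
located at a join of $Q_j$. Then $v \leq u_0 \leq \cdots \leq u_l \leq w$. Consecutive joins are boundedly
close, and the last is near $p'$. Finally $v \leq u_0 \leq v$, so the locations of $v$ and $u_0$ are boundedly
close.
\end{proof}

\begin{lemma}
\label{Lem:Run}
Fix gates $v$ and $w$ located at $1$. Let $c(k)$ be the weight of $v \leq kw$ minus $|k|$, when this relation
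holds, and $\infty$ otherwise. Then $c$ is recognizable.
\end{lemma}

\begin{proof}
Write $v = (1,B,f)$ and $w = (1,B',f')$. Suppose that $\df{g,h} \leq D$ and $v \leq ghw$.
By~\eqref{Eqn:Beyond} and~\eqref{Eqn:Cocycle} the defect $\df{g, hy}$ is bounded for all $y \in B'$. So by
Lemma~\ref{Lem:FiniteGates}, if $\bar g$ is in the class of $g$ for a suitable partition, then $\bar g h y \in
B$ and $f(\bar g h y) - |\bar g| = f(ghy) - |g|$ for all $y \in B'$. Thus $v \leq \bar g h w$ and $c(\bar g h) =
c(gh)$.
\end{proof}

\subsection{The graph}

\begin{proposition}
\label{Prop:Graph}
There is a connected, locally finite graph $X$, with vertex set $G \times \Omega$ for a finite set $\Omega$, on
which $G$ acts by left multiplication, with the following property: For all $\omega, \omega' \in \Omega$ the
function
\[
k \mapsto d_X \big( (1,\omega), (k,\omega') \big) - |k|
\]
is bounded and recognizable.
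\end{proposition}

\begin{proof}
Fix a large integer $n_0$. Let $\Gamma$ be the directed graph on the set of gates having an edge $v \to w$
whenever $v \leq w$ with weight in $[n_0, 3n_0]$. The weight is the length of the edge. Thinning out the sequence
of Lemma~\ref{Lem:Interpolate} shows that every relation $v \leq w$ of weight at least $n_0$ is realized by a
directed path.

Reversing direction in $\Gamma$ might give a shortcut, so we make reversal expensive. Let $\Gamma_2$ have a vertex
for each directed path $(e_1, e_2)$ in $\Gamma$; its location is that of the middle gate. For each directed path
$(e_1, e_2, e_3)$ join $(e_1, e_2)$ to $(e_2, e_3)$ by an edge having the length of $e_2$.

Taking middle gates sends a walk in $\Gamma_2$ to a walk in $\Gamma$ of the same length. Whenever the first walk
changes direction, the second crosses an edge and at once recrosses it. If there are $N$ changes then we may delete
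$N/2$ or more disjoint such pairs. This saves length at least $N n_0$ and leaves a walk with at most $N$ changes.
Each directed piece of that walk has length equal to the $\sigma$--distance between its ends, up to an error that is
independent of $n_0$. So, for $n_0$ large, a walk in $\Gamma_2$ from location $p$ to location $p'$ with $N$ changes
has length at least $\sigma(p,p') + N - C$.

Now add a vertex for each $g \in G$. Join it, by a \emph{toll edge} of length $M$, to each vertex of $\Gamma_2$
located within distance $R$ of $g$. Take $R$ large enough that the graph is connected and then take $M$ much larger
than $R$ and $C$. Subdivide all edges to have unit length. This gives $X$. The group acts freely, with finitely many
orbits of vertices and edges. A path from location $p$ to location $p'$, with a total of $N$ toll edges and changes
of direction, has length at least $\sigma(p,p') + N - C'$.

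Conversely, for any $x$ and $y$ the gate defined by $x$ and $\{x\}$ precedes the gate defined by $x$ and $\{x,y\}$.
These may be located at $x$ and $y$. So distance in $X$ exceeds $\sigma$ by at most a constant. It follows that $d_X -
\sigma$ is bounded. It also follows that every geodesic is a concatenation of boundedly many \emph{pieces}, with
bounded defect at every junction. Here a piece is a path of bounded length, or a directed path of $\Gamma_2$ traversed
forwards or backwards.

With finitely many exceptions up to $G$, a directed path from $(e_1, e_2)$ to $(e_3, e_4)$ exists exactly when the last
gate of $e_2$ precedes the first gate of $e_3$, with weight at least $n_0$. Its length is this weight plus the lengths of
$e_2$ and $e_3$. By Lemma~\ref{Lem:Run}, for each kind of piece and each pair of vertex orbits, the least length of a piece
with displacement $k$, minus $|k|$, is recognizable. (We use the value $\infty$ when there is no such piece. Moving an
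endpoint by a fixed element preserves recognizability, by Proposition~\ref{Prop:Product}.) Applying
Proposition~\ref{Prop:Product} boundedly many times, and taking a minimum, finishes the proof.
\end{proof}

\section{Finding a generating set}

\subsection{Spokes}

Fix $\omega_0 \in \Omega$ and identify $G$ with $G \times \{ \omega_0 \}$. We will choose elements $t_\omega$, with
$t_{\omega_0} = 1$, and take
\[
A = \big\{ t_\omega^{-1} \, s \, t_{\omega'} : (1,\omega) \mbox{ and } (s, \omega') \mbox{ are adjacent in } X \big\}
\smallsetminus \{ 1 \}.
\]
This is a finite symmetric generating set. For $\omega \neq \omega_0$ join $(g, \omega)$ to $g t_\omega \in G$ by a
\emph{spoke} of length zero. Then $d_A$ is the distance in $X$ with the spokes added. We use $d_A$ for all vertices of this
graph. In statements about betweenness a vertex $(g, \omega)$ stands for $g$.

Since $G$ has no non-trivial finite normal subgroup, there are non-commensurable pseudo-Anosov elements $\alpha$ and $\beta$
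whose maximal elementary subgroups are $\langle \alpha \rangle$ and $\langle \beta \rangle$ \cite{DGO, Hull}. By the WPD
property~\cite{BF} distinct translates of their axes in $\calC(S)$ have bounded projections to one another. Put
\[
t_\omega = \alpha^{N n_1} \beta^{N n_2} \alpha^{N n_3} \cdots ,
\]
with $m$ syllables. Here the $n_j$, for all $\omega$ together, are distinct integers in $[m|\Omega|, 2m|\Omega|]$. We regard each
spoke as the edge path in $G$ spelled by its word. Fix $N$ large. Then these paths project to parameterized quasi-geodesics in
$\calC(S)$, with constants independent of $m$.

\begin{lemma}
\label{Lem:Small}
The projection in $\calC(S)$ of one spoke to a different spoke covers at most a fraction $C/m$ of the latter.
\end{lemma}

\begin{proof}
Suppose that the two follow each other along three full consecutive syllables. Each of these syllables shares its axis with a
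syllable of the other spoke. The two outer axes determine the length of the middle syllable up to a bounded error. As $N$ is large,
the middle syllables are the same syllable of the same word. So an element of $G$ takes one spoke to the other and preserves the
middle axis. It cannot reverse this axis, so it also preserves the outer axes. Thus it is trivial.
\end{proof}

\begin{lemma}
\label{Lem:Bottleneck}
There is a constant $L_1$, independent of $m$, with the following property: Suppose that $h_0, \ldots, h_l$ is a spoke, and that in
$\calC(S)$ the points $y$ and $x$ project to it before $h_{j - L_1}$ and after $h_{j + L_1}$, respectively. Then $h_j$ is between $y$
and $x$, with constant independent of $m$.
\end{lemma}

\begin{proof}
This is clear in $\calC(S)$. Let $W$ be a proper domain. If $\bdy W$ is far from $h_j$ in $\calC(S)$ then it is far from one of the
geodesics joining $h_j$ to $y$ and to $x$. If it is near $h_j$ then it is far from the geodesic joining $y$ to $h_{j - L_1}$. In either
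case, by bounded geodesic image, $\pi_W(h_j)$ is boundedly close to $\pi_W(y)$ or to $\pi_W(x)$.
\end{proof}

\begin{lemma}
\label{Lem:Spokes}
For $m$ sufficiently large the following holds. Suppose that a spoke lies on a shortest path from $y$ to $x$ having no repeated vertex.
Then for every $p$ between $y$ and $x$ the spoke is between $y$ and $p$ or is between $p$ and $x$.
\end{lemma}

\begin{proof}
Let $h_0, \ldots, h_l$ be the spoke, in the order of travel. It is preceded by a maximal subpath in $X$, starting at $b$, and is followed by
one ending at $b'$. These may be trivial. Suppose that in $\calC(S)$ the points $b$ and $b'$ project to $h_s$ and $h_{s'}$. By
Lemma~\ref{Lem:Bottleneck} there are $j \leq j'$, with $j' - j \leq \max \{ s' - s, 0 \} + 4L_1$, so that $h_j$ is between $b$ and $h_0$
while $h_{j'}$ is between $h_l$ and $b'$.

The path is no longer than the one going from $b$ to $b'$ inside $X$. By Propositions~\ref{Prop:Sigma} and~\ref{Prop:Graph} this gives
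\[
\sigma(h_0, h_j) + \sigma(h_{j'}, h_l) \leq \sigma(h_j, h_{j'}) + C,
\]
with $C$ independent of $m$. The spoke is a uniform quasi-geodesic for $\sigma$. So there is $\kappa > 0$, independent of $m$, with $s' - s
\geq \kappa l$ once $m$ is large.

The preceding spoke, if any, ends at $b$ and the following spoke, if any, starts at $b'$. Both are distinct from the given one. By
Lemma~\ref{Lem:Small}, for $m$ large their projections to it are at least $\kappa l / 2$ steps apart, in the correct order. This holds for every
spoke of the path. By Lemma~\ref{Lem:Broken} the projections of $y$ and $x$ to the given spoke are at least $\kappa l / 3$ steps apart. So the
projection of $p$ is at least $\kappa l / 6$ steps after that of $y$, or as far before that of $x$. Now apply Lemma~\ref{Lem:Bottleneck}, recalling
that once $m$ is fixed the spokes have bounded diameter.
\end{proof}

Fix such an $m$, and hence $A$.

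\begin{proposition}
\label{Prop:Word}
Every vertex of an $A$--geodesic is between its endpoints. For every $D$ there are a constant $C$ and a finite partition of $G$ with the following
property: If $\df{g,h} \leq D$ then $|g|_A + |h|_A \leq |gh|_A + C$, and $|gh|_A - |g|_A$ depends only on $h$ and the class of $g$.
\end{proposition}

\begin{proof}
An $A$--geodesic from $y$ to $x$ lifts to a shortest path in $X$ with spokes. After cancelling spokes that are immediately recrossed it has no repeated
vertex. Apply Lemma~\ref{Lem:Spokes} with $p = x$, to the path and to its initial parts. If $[a,b]$ is a maximal subpath in $X$ then we find that $a$ is
between $y$ and $b$, and $b$ is between $y$ and $x$. The subpath is a geodesic in $X$, so its vertices are between $a$ and $b$. This proves the first
statement.

Now put $y = g^{-1}$ and $x = h$, so that $1$ is between $y$ and $x$. By Lemma~\ref{Lem:Spokes} some maximal subpath $[a,b]$ in $X$ has $a$ between $y$
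and $1$, and $b$ between $1$ and $x$. Thus $1$ is between $a$ and $b$, and
\[
d_A(y,x) = d_A(y,a) + d_X(a,b) + d_A(b,x).
\]
The middle term differs from $d_X(a,1) + d_X(1,b)$ by a bounded amount. This gives the stated inequality. Comparing with a path through $1$ it also shows
that
\[
\theta = d_A(y,a) + \sigma(a,1) - d_A(y,1)
\]
is bounded.

Write $a = (u^{-1}, \omega)$. Classify $g$ by its class in Theorem~\ref{Thm:Structure}, together with the set of all triples $(\omega, \mbox{class of } u,
\theta)$ given by vertices $a$ for which $\theta$ obeys the bound just found. Here the class of $u$ refers to a partition serving for all of the functions in
Proposition~\ref{Prop:Graph}. If $\bar g = \bar y^{-1}$ is classified as $g$ is then it has a vertex $\bar a$ with the same triple. So
\[
d_X(\bar a, b) - \sigma(\bar a, 1) = d_X(a,b) - \sigma(a,1).
\]
The path from $\bar y$ through $\bar a$ and $b$ to $x$ now shows that $|\bar g h|_A - |\bar g|_A \leq |gh|_A - |g|_A$. Since $\df{\bar g, h} = \df{g,h}$,
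equality follows by symmetry.
\end{proof}

\subsection{Growth}

\begin{theorem}
\label{Thm:Main}
Suppose that $S$ is a connected orientable surface of finite type. Then $\MCG(S)$ has a finite symmetric generating set $A$ so that there are finitely many
cone types, the geodesic words form a regular language, and the growth series is rational.
\end{theorem}

\begin{proof}
If $\xi(S) \leq 1$ then $\MCG(S)$ is virtually free and Cannon's theorem~\cite{Cannon, ECH} applies. So suppose that $\xi(S) \geq 2$, and first consider $G$.

By the first part of Proposition~\ref{Prop:Word} there is $D$ so that $\df{g,h}$ and $\df{g, ha}$ are at most $D$ whenever $h$ is in the cone type of $g$ and $a
\in A$. Take the partition given by the second part. The class of $g$ determines its cone type. So there are finitely many cone types, and the geodesic words form
a regular language.

Order $A$. Call a geodesic word $a_1 \cdots a_n$ \emph{normal} if, for every $j$, the letter $a_j$ is the least $a \in A$ with $|a_1 \cdots a_j a^{-1}|_A = j - 1$.
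Every element has exactly one normal word. Suppose that a normal word represents $g$. Whether a continuation of it is normal depends only on the cone type of $g$
and on the numbers $|gha^{-1}|_A - |g|_A$, for $h$ in that cone type. These are determined by the class of $g$. So the normal words form a regular language, and
their generating function is the growth series.

If $\MCG(S) \to G$ has a kernel $\{1, z\}$ then take the preimage of $A$ together with $z$. Every element other than $z$ has the same length as its image, and $z$
occurs in no geodesic word of length two or more. All three conclusions follow.
\end{proof}

Suppose that $\{ \tau_i \}$ is a sliding and splitting sequence of birecurrent train tracks whose vertex cycles $V(\tau_i)$ fill $S$. Choose $x_i \in \MCG(S)$ so that
$x_i \mu$ has uniformly bounded intersection with $V(\tau_i)$. We say that the $x_i$ \emph{occur along} the sequence.

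\begin{corollary}
\label{Cor:Split}
For any surface $S$ with $\xi(S) \geq 2$ there is a constant $C$ with the following property: Geodesics for $A$ project to $C$--unparameterized quasi-geodesics in the
curve complex of every subsurface. If $x, p, y \in \MCG(S)$ occur in this order along a splitting sequence then $d_A(x,p) + d_A(p,y) \leq d_A(x,y) + C$.
\end{corollary}

\begin{proof}
The first statement follows from Proposition~\ref{Prop:Word}, applied to all subpaths. By~\cite[Theorem~5.5]{MMS} a splitting sequence projects to a uniform unparameterized
quasi-geodesic in every $\calC(Y)$. So $p$ is between $x$ and $y$, and Proposition~\ref{Prop:Word} applies again.
\end{proof}

\end{document}
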